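\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pin}{pin}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title{Smoothings of semi-log-canonical surfaces}
\author{Claude}
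\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-normal surface may be smoothable near each of its points and have no global smoothing, because local smoothings must match along the double curve. We study this matching for arbitrary semi-log-canonical singularities. At a degenerate cusp, or a $\Z/2$-quotient of one, we show that the possible orders of a smoothing along the double curve are the negatives of the self-intersections of anticanonical cycles on certain rational surfaces.

Our main result is a numerical condition which is necessary for the smoothability of any stable surface $X$, and sufficient if $H^2(X,T_X)=0$ and the double curve has arithmetic genus zero. The same condition decides the smoothability of every semi-log-canonical del Pezzo surface. We also complete the list of smoothable semi-log-canonical surface singularities.

\medskip
\noindent{\em keywords:} stable surface, $\Q$-Gorenstein smoothing, degenerate cusp, Looijenga pair
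\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The stable surfaces of \cite{KSB}, namely the projective surfaces with semi-log-canonical (slc) singularities and ample canonical class, have a compact moduli space. Only some of them are limits of surfaces of general type, and to describe the boundary of the classical moduli space one has to decide which ones. The same question arises for slc del Pezzo surfaces.

If $X$ is normal and $H^2(X,T_X)=0$, the question is local, and the smoothable normal singularities are now known. See \cite{KSB} for quotient singularities, \cite{Pr} and its references for simple elliptic singularities and their quotients, \cite{Lo,GHK1} for cusps, and \cite{Si,PS} for quotients of cusps.

If $X$ is not normal, local smoothings have to match along the double curve $Y$. Since the work of Friedman \cite{Fr} this has been studied through the sheaf $\cT^1_X=\mathcal Ext^1(\Omega_X,\OO_X)$. Tziolas \cite{Tz2} proved that an lci variety is formally smoothable if $\cT^1_X$ is globally generated and $H^1(\cT^1_X)=H^2(T_X)=0$. This sheaf, or its $\Q$-Gorenstein version, was computed by Hacking \cite{Ha} at orbifold double crossings, by Tziolas \cite{Tz1} in the presence of degenerate cusps of embedding dimension at most $4$, and by Fantechi, Franciosi and Pardini \cite{FFP} for semi-smooth varieties. This approach leaves out the points whose index one cover is not lci. It is also not sharp, even for semi-smooth surfaces (Example \ref{ex: scroll}).

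In this paper we treat all slc surfaces. Along $Y$ a smoothing has an equation $xy=t^ms+O(t^{m+1})$, and we work with its {\em leading term} $t^ms$. When $m>1$, the section $s$ can have poles that no first order deformation has. The problem is to find out which ones.

The difficult points are the degenerate cusps and their quotients by an involution; we call them {\em cuspidal}. The index one cover of a cuspidal point is a cycle of toric germs $Z_1,\dots,Z_n$ glued along curves $Y_1,\dots,Y_n$, and the covering group $G$ has order at most $2$. A {\em mirror} of the point is a rational surface $S$ with an anticanonical cycle $D=D_1+\dots+D_n$, having at the nodes of $D$ the cyclic quotient singularities dual to the $Z_i$. If $G\ne1$ it must also be symmetric (Definition \ref{def: mirror}). We write $\nu(C)$ for the degree of the normal bundle of a curve $C$, which is $C^2$ up to the corrections in \eqref{eq: nu}.

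Our first result is an analogue of Looijenga's conjecture for non-normal points (see Propositions \ref{prop: suff} and \ref{prop: nec}):

\begin{thm}\label{thm: local}
A cuspidal point has a smoothing whose leading term has orders $\beta_1,\dots,\beta_n$ along $Y_1,\dots,Y_n$ if and only if it has a mirror $(S,D)$ with $\nu(D_i)=-\beta_i$ for all $i$.
\end{thm}

Mirrors always exist (Proposition \ref{prop: exist}), and this completes the list of smoothable slc surface singularities:

\begin{cor}\label{cor: list}
A non-normal slc surface singularity is smoothable if and only if it is cuspidal, a pinch point, or an orbifold double crossing $(xy=0)/\frac1r(1,-1,a)$.
\end{cor}

For degenerate cusps this is due to Stevens \cite{St}, and for non-cuspidal points it is in \cite{KSB,Ha}; the new case is that of quotients of degenerate cusps.

Now let $X$ be projective and choose a mirror $(S_p,D_p)$ at each cuspidal point $p$. Let $B$ be a component of $Y$, let $\bar B$ be its preimage in the normalization of $X$, and let $\pin(B)$ be the number of pinch points on $B$. The {\em excess} of $B$ is
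\begin{equation}\label{eq: excess}
e(B):=\nu(\bar B)+2\pin(B)+\sum_p\frac1{|G_p|}\sum_{Y_i\to B}\nu(D_{p,i}),
\end{equation}
where the inner sum runs over the curves $Y_i$ of the index one cover of $p$ that map to $B$. Our main result is the following (see \S\ref{ssec: main}):

\begin{thm}\label{thm: main}
Let $X$ be a projective slc surface with $K_X$ or $-K_X$ ample. Consider the conditions:
\begin{enumerate}[\rm(a)]
\item every singular point of $X$ is smoothable;
\item there is a choice of mirrors such that $e(B)\ge0$ for all components $B$ of $Y$.
\end{enumerate}
Then:
\begin{enumerate}[\rm(i)]
\item if $X$ is smoothable, {\rm(a)} and {\rm(b)} hold;
\item if $H^2(X,T_X)=H^1(Y,\OO_Y)=0$ and {\rm(a)} and {\rm(b)} hold, $X$ is smoothable;
\item if $H^2(X,T_X)=0$, {\rm(a)} holds and
\[\nu(\bar B)+2\pin(B)\ge 2g(B)+\textstyle\sum_b c_b\]
for all $B$, then $X$ is smoothable. Here $g(B)$ is the geometric genus, $b$ runs over the branches of $B$ at cuspidal points, and $c_b$ is a constant depending only on the germ and the branch.
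\end{enumerate}
\end{thm}

For a normal crossing triple point one may take as mirror the plane with three lines; then $e(B)\ge0$ is the classical triple point inequality, and $c_b=0$. The hypotheses of (ii) hold automatically when $-K_X$ is ample (see \S\ref{ssec: dP}):

\begin{cor}\label{cor: dP}
An slc del Pezzo surface is smoothable if and only if it satisfies {\rm(a)} and {\rm(b)}.
\end{cor}

This includes the surfaces of types C and D of \cite{Ha}, which are those with a cuspidal point. Restrictions on the degenerations of $\pp^2$ of these types were recently found by Moraga and Z\'u\~niga \cite{MZ}.

Several of our tools are borrowed. Smoothings of degenerate cusps were constructed from anticanonical pairs by Gross, Hacking and Keel \cite{GHK1}, and the ``if'' part of Theorem \ref{thm: local} is close to their result when $G=1$. Our construction follows Engel \cite{En}, using Symington's surgery \cite{Sy} and surfaces glued from toric pieces as in \cite{GS}. For the converse we regard the Milnor fibre as a symplectic manifold through the imaginary part of its volume form, close it up by a symplectic cut, and apply a theorem of Li and Mak \cite{LM}. The involution is then controlled through its action on homology, as is done for normal cusps by Park and Shin \cite{PS}.

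In section \ref{sec: leading} we define leading terms and mirrors. In section \ref{sec: glue} we show how to glue local smoothings with matching leading terms. Sections \ref{sec: suff} and \ref{sec: nec} contain the two halves of Theorem \ref{thm: local}, and section \ref{sec: global} the global results. Mirrors are constructed in the Appendix.

\medskip
\noindent{\bf Notation and Conventions.}
We work over $\C$, and germs are analytic. A {\em smoothing} is a flat deformation $\mathcal X$ over a germ of a smooth curve $\Delta$, with parameter $t$, such that $K_{\mathcal X}$ is $\Q$-Cartier and the general fibre has at most rational double points (RDP). So a stable surface is smoothable if it is a limit of canonical models. We write $\bar X$ for the normalization of $X$, and $\bar Y\subset\bar X$, $Y\subset X$ for the curves defined by the conductor.

\section{The leading term of a smoothing}\label{sec: leading}

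The first subsection recalls known facts. In the other two we introduce the objects that appear in Theorem \ref{thm: local}.

\subsection{Non-normal slc points}\label{ssec: points}
We refer to \cite[\S4]{KSB} and \cite[\S3.3]{Ko}. At a point of $\bar Y$ the pair $(\bar X,\bar Y)$ is of one of three types. It is {\em plt}, a cyclic quotient of $(\C^2,x=0)$; or {\em toric}, a cyclic quotient of $(\C^2,xy=0)$; or {\em dihedral}, the quotient of a toric pair by an involution that exchanges the two branches and is free off the origin.

A point of $Y$ with plt preimages is semi-log-terminal. It is smoothable only if it is a pinch point $u^2=v^2w$ or an orbifold double crossing $(xy=0)/\frac1r(1,-1,a)$, with $r\ge1$ and $a$ prime to $r$ \cite[Prop.~6.1]{Ha}. In the other cases the group of the index one cover has a fixed point on every fibre of an equivariant deformation.

The remaining points of $Y$ are the cuspidal ones. Each has the form $(Z,0)/G$, described as follows. Take strictly convex cones $\sigma_1,\dots,\sigma_n$ in lattices $N_i$ of rank two, with indices modulo $n\ge1$, and let $Z_i$ be the affine toric surface of $\sigma_i$. The degenerate cusp $Z$ is obtained by identifying the second boundary curve of $Z_{i-1}$ with the first one of $Z_i$, through their monomial coordinates $z$. We call the resulting curve the {\em branch} $Y_i$.

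The group $G$ is trivial, or is generated by a monomial involution $\iota$ that is free off the origin and acts as a reflection on the cycle of cones and branches. If $\iota$ preserves $Y_i$, it exchanges the two sheets and acts on $Y_i$ by $z\mapsto-z$. If it preserves $Z_i$, it acts on the torus by $(a,b)\mapsto(-a,b^{-1})$ in suitable coordinates. The germ is determined by the cones and the reflection.

The toric volume forms glue to a generator $\Omega_0$ of $\omega_Z$, with $\iota^*\Omega_0=-\Omega_0$. A smoothing of $Z/G$ is the same as an equivariant smoothing of $Z$ such that $G$ acts freely on the general fibre \cite[\S3]{Ha}.

\subsection{Leading terms and their orders}\label{ssec: orders}
Near a double crossing, a smoothing has an equation $xy=t^ms(z)+O(t^{m+1})$ with $s\not\equiv0$. We view $s$ as the section $s(z)\,\partial_x\otimes\partial_y$ of $\cT^1_X$, which is the tensor product of the normal bundles of $Y$ in the two sheets. We call $t^ms$ the {\em leading term} and $m$ the {\em multiplicity}, and we use the same words for formal deformations.

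Where $s\ne0$, the sheaf $\cT^1_{\mathcal X/\Delta}$ is locally $\OO_Y[t]/(t^m)$ and the Kodaira--Spencer class is $mt^{m-1}s$. So $m$ and $s$ do not depend on the coordinates. Since $\cT^1_{\mathcal X/\Delta}$ is coherent and restricts to $\cT^1_X$ at double crossings (cf.~\cite[\S2]{FFP}), $s$ is meromorphic at the other points of $Y$.

Write a plt or toric point as $\C^2_{x,y}/\mu_r$. A meromorphic section $k(y)\partial_x$ of the normal bundle of the branch $x=0$ has {\em order} $\frac1r\ord k$. At a dihedral point we compute orders on the toric double cover. If $C\subset\bar Y$ is compact and irreducible, the orders of a rational section of its normal bundle add up to
\begin{equation}\label{eq: nu}
\nu(C):=C^2-\sum_{\text{nodes of }C}\frac2r-\sum_{\text{dihedral points of }C}\frac1r ,
\end{equation}
where $r$ refers to the toric germ in question. Indeed, the two branches of a toric germ have intersection number $1/r$. We extend $\nu$ additively to reducible curves.

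Let $B$ be a component of $Y$. The normalization of $\bar B$ is a double cover of the normalization $B'$ of $B$, and $s$ pulls back to a section of the tensor product of two normal bundles. For $b\in B'$, let $\ord_b(s)$ be half the sum of the orders of this pullback at the points over $b$. If $B$ is compact, then
\begin{equation}\label{eq: degree}
\sum_{b\in B'}\ord_b(s)=\nu(\bar B).
\end{equation}
At a cuspidal point $p$ we denote by $\beta_i$ the order along $Y_i$ of the pullback of $s$ to $Z$. The points of $B'$ over $p$ contribute $\frac1{|G|}\sum_{Y_i\to B}\beta_i$ to \eqref{eq: degree}.

\begin{lem}\label{lem: slt}
The leading term of a smoothing has order $\ge0$ at an orbifold double crossing and order $\ge-2$ at a pinch point. Conversely, if $s$ has order exactly $0$, resp.\ $-2$, and $m>0$ is even, then $t^ms$ is the leading term of a local smoothing.
\end{lem}
\begin{proof}
In the first case the smoothings are quotients of $xy=h(z^r,t)$, and the claims are clear.

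At a pinch point $\cT^1=\C\{w\}\oplus\C v$. So, modulo any power of $t$, a deformation can be written $u^2=v^2w+2a(t)v+h(w,t)$. For $w\ne0$ this reads
\[u^2-w(v+a/w)^2=h-a^2/w .\]
Thus the leading coefficient $k(w)$ of the right hand side has at most a simple pole. The curve $\bar Y$ has coordinate $z=\sqrt w$, and the functions $u\pm zv$ restrict to $\pm2zv$ on the two sheets. Hence $s$ pulls back to $-\frac{k}{4z^2}\,\partial_v\otimes\partial_v$, and $\ord(s)=\ord(k)-1\ge-2$.

For the converse take $u^2=v^2w+2t^{m/2}a(w)v$ with $a$ a unit. Its general fibre is smooth, and $k=-a^2/w$ is an arbitrary function with a simple pole.
\end{proof}

A vector field $v$ acts on $\cT^1$ by Lie derivative. Given $s$, we put $\lambda(v):=-(L_vs)/s$. This is a meromorphic function on $Y$, depending $\OO$-linearly on $v$. For example, $\lambda(x\partial_x)=1$.

\begin{lem}\label{lem: aut}
Let $s$ be a $G$-invariant meromorphic section of $\cT^1_Z$, nonzero on each branch, and let $h$ be a $G$-invariant function on the germ of $\bigcup Y_i$.
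\begin{enumerate}[\rm(i)]
\item If $h(0)=1$, an equivariant automorphism of $(Z,0)$ takes $s$ to $hs$.
\item If $h(0)=0$, there is an invariant vector field $v$ with $\lambda(v)=h$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $Z_i=\C^2_{x,y}/\mu_r$, with $Y_i=\{x=0\}$, and let $h_i=h|_{Y_i}$. In case (i) use on $Z_i$ the map
\[(x,y)\mapsto\big(x\,h_i(y^r)^{1/2},\ y\,h_{i+1}(x^r)^{1/2}\big).\]
In case (ii) use the field $\frac12\big(h_i(y^r)x\partial_x+h_{i+1}(x^r)y\partial_y\big)$. The maps are the identity on the branches and the fields vanish there, so they glue. They are equivariant by construction.
\end{proof}

\subsection{Mirrors}\label{ssec: mirrors}
A {\em Looijenga pair} is a smooth projective rational surface with an anticanonical cycle of rational curves. A {\em corner} blow-up is centred at a node of the cycle, and the cycle is replaced by its reduced total transform. An {\em interior} blow-up is centred at a smooth point of the cycle, which is replaced by its strict transform.

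After corner blow-ups every Looijenga pair has a {\em toric model} \cite[Prop.~1.3]{GHK1}. That is, it is obtained from a smooth toric surface by interior blow-ups, say $k_u$ of them on the curve of the ray $u$. Let $\rho(a,b)=(a,-b)$. We call a toric model {\em symmetric} if its fan is $\rho$-invariant, $k_{\rho u}=k_u$ for all $u$, and $k_u$ is even for $u=\pm(1,0)$. For a suitable choice of centres, such a pair has an involution that is free off the cycle (cf.~\cite{Si}).

\begin{defn}\label{def: mirror}
A {\em mirror} of $Z/G$ is a normal projective rational surface $S$ with an anticanonical cycle $D=D_1+\dots+D_n$, such that:
\begin{enumerate}[(i)]
\item $S$ is smooth away from the nodes of $D$;
\item at the node between $D_i$ and $D_{i+1}$, the pair $(S,D)$ is the toric germ $\Spec\C[\sigma_i\cap N_i]$, with $D_i$ and $D_{i+1}$ corresponding to the rays of $Y_i$ and $Y_{i+1}$;
\item if $G\ne1$, some resolution of $S$, toric over the nodes, has a symmetric toric model for which $\rho$ induces the same reflection as $\iota$.
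\end{enumerate}
The numbers $\nu(D_i)$ are defined by \eqref{eq: nu}.
\end{defn}

Condition (ii) says that if $Z_i$ is of type $\frac1r(1,a)$, then the node is of type $\frac1r(1,r-a)$. The following is proved in Appendix \ref{app: A}.

\begin{prop}\label{prop: exist}
Every cuspidal point has a mirror.
\end{prop}

Both halves of Theorem \ref{thm: local} use the same toric computation. Consider a side of a rational polygon, lying on the horizontal axis, with the polygon above it. Let the cones at its left and right ends be
\[\sigma'=\langle(1,0),(a',r')\rangle,\qquad\sigma''=\langle(-1,0),(a'',r'')\rangle .\]
The {\em self-intersection} of the side is the rate at which it lengthens when pushed outwards, namely $a'/r'-a''/r''$. This is the value of $\nu$ on the corresponding curve of the toric surface that has the polygon as moment image.

\begin{lem}\label{lem: toric}
Glue the toric surfaces of the cones $\sigma'$, $\sigma''$ along the curves of the horizontal rays. Let $x=\chi^{(1,0)}$ on the first and $y=\chi^{(-1,0)}$ on the second. Then the order of $\partial_x\otimes\partial_y$ at the origin is minus the self-intersection of the side.
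\end{lem}
\begin{proof}
The function $x$ vanishes to order $1$ on the glued curve and to order $a'$ on the other boundary curve, and these meet with intersection number $1/r'$. So $\partial_x$ has order $-a'/r'$. In the same way $\partial_y$ has order $a''/r''$.
\end{proof}

\section{Gluing local smoothings}\label{sec: glue}

In this section $W$ is a reduced surface, either a compact complex space or a separated scheme of finite type. It has only double crossings outside a finite set $\Sigma$, and $Y$ is its double curve.

We fix a positive integer $m$ on each component of $Y$, and a meromorphic section $s$ of $\cT^1_W$ along $Y$ with no zeros or poles outside $\Sigma$. Let $\Theta\subset T_W$ be the kernel of $\lambda$ and let $\cQ$ be its image. Regarding $m$ as a meromorphic function on $Y$, we set $\cQ':=\cQ+\C m$. This sheaf equals $\cQ=\OO_Y$ outside $\Sigma$.

The next result is a variant of the usual argument of logarithmic deformation theory. We allow each local model to change its parameter, and this accounts for the use of $\cQ'$ in place of $\cQ$.

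\begin{prop}\label{prop: glue}
Suppose that for each $p\in\Sigma$ we are given a formal deformation of a neighbourhood of $p$ with leading term $t^ms$. Assume that either
\begin{enumerate}[\rm(i)]
\item $H^2(W,\Theta)=0$, or
\item $H^2(W,T_W)=0$ and $H^1(Y,\cQ')=0$.
\end{enumerate}
Then $W$ has a formal deformation with leading term $t^ms$ which, near each $p\in\Sigma$, is isomorphic to the given one up to a substitution $t\mapsto t+O(t^2)$.
\end{prop}
\begin{proof}
At a point of $Y\setminus\Sigma$ choose (analytic or \'etale) coordinates with $s=\partial_x\otimes\partial_y$. Any deformation with leading term $t^ms$ is locally isomorphic to $xy=t^m$. For $a\in\C$, the derivations of this model that send $t$ to $at$ are
\[\alpha\,x\partial_x+\gamma\,y\partial_y+\delta\,\partial_z+a\,t\partial_t,\qquad\alpha+\gamma=am .\]
Their restrictions to $W$ are exactly the fields $v$ with $\lambda(v)=am$. The automorphisms over $\C[[t]]$ that are the identity modulo $t^k$, $k\ge1$, are the exponentials of $t^k$ times the derivations with $a=0$.

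Let $U$ be a Stein (or affine) open set disjoint from $\Sigma$. Since $\Theta$ has no higher cohomology on $U$, it follows order by order that $U$ has a deformation with leading term $t^ms$, unique up to isomorphism. Likewise, every vector field on $U$ with $\lambda(v)=am$ lifts to a derivation sending $t$ to $at$.

Choose a finite Stein (or affine) cover $\{U_\alpha\}$ such that each point of $\Sigma$ lies in only one $U_\alpha$, and each $U_\alpha$ contains at most one point of $\Sigma$. We take it fine enough that every $U_\alpha$ carries a deformation as in the statement. The overlaps avoid $\Sigma$, so on them we can choose isomorphisms $\phi_{\alpha\beta}=\phi_{\beta\alpha}^{-1}$ of deformations. Suppose these satisfy the cocycle condition modulo $t^k$. The defect modulo $t^{k+1}$ is a $2$-cocycle $\theta$ with values in $\Theta$.

We claim that $\theta=\delta c$ for a $1$-cochain $c$ of $T_W$ such that
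\[\lambda(c_{\alpha\beta})=(a_\alpha-a_\beta)m,\qquad a_\alpha\in\C .\]
In case (i) this holds with $a_\alpha=0$. In case (ii), write $\theta=\delta c$ in $T_W$. Then $\lambda(c)$ is a $1$-cocycle of $\cQ'$, so it is the coboundary of a $0$-cochain $\lambda(v_\alpha)+a_\alpha m$. Replacing $c$ by $c-\delta v$ proves the claim.

Lift $c_{\alpha\beta}$ to a derivation $\wt c_{\alpha\beta}$ sending $t$ to $(a_\alpha-a_\beta)t$, and compose $\phi_{\alpha\beta}$ with $\exp(-t^k\wt c_{\alpha\beta})$. At the same time, replace the parameter over $U_\alpha$ by $\exp(-a_\alpha t^{k+1}\partial_t)\,t$. The new isomorphisms respect the new parameters, and they satisfy the cocycle condition modulo $t^{k+1}$. The process converges $t$-adically.
\end{proof}

\section{From a mirror to a smoothing}\label{sec: suff}

In this section we prove the ``if'' part of Theorem \ref{thm: local}, with a supplement needed for Theorem \ref{thm: main}(iii).

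\begin{prop}\label{prop: suff}
Let $(S,D)$ be a mirror of $Z/G$. Then $Z/G$ has a smoothing with $\beta_i=-\nu(D_i)$. Moreover, after suitable interior blow-ups on the $D_i$, there is such a smoothing with the same multiplicity on all branches.
\end{prop}

\subsection{The polygon}\label{ssec: polygon}
Take a toric model of a resolution $\wt S$ of $S$, and a rational convex polygon whose normal fan is the fan of the model. For each interior blow-up we perform Symington's surgery on the corresponding side. In affine coordinates $(\xi,\zeta)$ in which the polygon lies above the side $\zeta=0$, we remove the triangle with vertices $(0,0)$, $(\epsilon,0)$, $(0,\epsilon)$. We then glue its two inner edges by the shear
\begin{equation}\label{eq: shear}
(\xi,\zeta)\mapsto(\xi+\epsilon-\zeta,\zeta).
\end{equation}
We take the triangles rational, small and disjoint. A surgery keeps the side straight and lowers its self-intersection by one. It creates a singular point of the affine structure at the apex, whose monodromy fixes the horizontal direction.

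The result is a disc whose sides have the self-intersections of the anticanonical cycle of $\wt S$. Consider the chain of sides corresponding to the curves over a node of $D$. A collar of this chain is isomorphic to a collar of the boundary of $\sigma_i$ with its vertex truncated, and we fill in the missing corner. We obtain an integral affine disc $P$ with singular points in its interior. It has $n$ corners $\sigma_i$, and $n$ sides of self-intersections $\nu(D_i)$.

A further surgery on the $i$-th side corresponds to an interior blow-up on $D_i$, and shortens this side by $\epsilon$. Using sufficiently many sufficiently small triangles, we can make all sides equally long, if we wish.

All data are rational. After rescaling, $P$ has a simplicial triangulation by lattice triangles of area $\frac12$ in which the singular points are vertices. We arrange that each singular vertex has an edge in the invariant direction, whose other end is not singular. We fix one such edge for each singular vertex and call it {\em marked}. Let $m_i$ be the lattice length of the $i$-th side.

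If $G\ne1$ we start from a symmetric toric model and make all choices $\rho$-invariant. The numbers $k_u$ are even on the two sides that cross the axis of $\rho$, so we can keep the removed triangles away from the axis. We also require the axis to be a union of edges.

\subsection{A normal crossing model}
For a vertex $v$, let $V_v$ be the smooth toric surface whose fan is the star of $v$. If $v$ is singular, we first cut the star along the marked edge. By \eqref{eq: shear} it then develops to a complete fan.

For each edge $e=vv'$, identify the corresponding curves of $V_v$ and $V_{v'}$ torically, and call the result $C_e$. By \cite[Thm.~5.4]{Fe} we obtain a scheme $W$ in which every finite set lies in an affine open set. It has simple normal crossings, with a triple point for each triangle. The compact components and the compact double curves correspond to the interior vertices and the interior edges.

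For an interior edge set $d_e:=(C_e^2)_{V_v}+(C_e^2)_{V_{v'}}+2$. If $e$ is not marked, both fans see the two adjacent triangles as the same plane quadrilateral, and $d_e=0$. If $e$ is marked, let it have direction $(1,0)$, with neighbouring rays $(k,1)$ and $(l,-1)$ at the singular vertex. Developing the star replaces $(l,-1)$ by $(l-1,-1)$. This raises $C_e^2$ by one, so $d_e=1$.

At the triple point of a triangle $\tau$ we have monomial coordinates $x,y,z$. Let $s_\tau$ be the leading term of $xyz=t$. If $\tau$ and $\tau'$ share the edge $e$, and $C_e$ is the $z$-axis, then $s_{\tau'}=z^{d_e}s_\tau$ on $C_e$. Define $s$ on $C_e$ to be $s_\tau+s_{\tau'}$ if $e$ is marked, and $s_\tau$ otherwise.

Let $\Sigma$ consist of the triple points and the zeros of $s$, which are simple. Near each point of $\Sigma$ there is a deformation with leading term $ts$ and smooth general fibre, of the form
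\[xyz=t(1+\epsilon_1x+\epsilon_2y+\epsilon_3z),\qquad\epsilon_j\in\{0,1\}.\]

If $G\ne1$ we change the gluing by signs, as follows. For $v$ off the axis, let $\iota\colon V_v\to V_{\rho v}$ be induced by $\rho$. For $v$ on the axis, let $\iota$ act on $V_v$ by $(a,b)\mapsto(-a,b^{-1})$. On and above the axis we glue and define $s$ as before, and below the axis we transport these data by $\iota$.

This is consistent along an edge $e$ of the axis. Indeed, the coordinate on $C_e$ is $b$, and $s=\partial_a\otimes\partial_{a'}$, where $a'$ is the monomial $a^{-1}$ on the second component; both $a$ and $a'$ change sign under $\iota$. The only fixed points of $\iota$ are the points $b=\pm1$ of these curves. We add them to $\Sigma$, with local model $aa'=t$. The involution is free on the general fibre of this model.

\begin{lem}\label{lem: contraction}
We have $H^j(W,\OO_W)=0$ for $j>0$, and $\Spec H^0(W,\OO_W)$ is equivariantly isomorphic to $Z$. The map $\pi\colon W\to Z$ is proper, and only its fibre over $0$ can have dimension two.
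\end{lem}
\begin{proof}
Use the resolution of $\OO_W$ by the structure sheaves of components, double curves and triple points. These are toric varieties whose fans have convex support, so they have no higher cohomology.

The complex of global sections splits according to monomials. The constants give the cochain complex of the disc $P$. Each positive power of the coordinate of $Y_i$ gives the cochain complex of the $i$-th side, which is an interval. Each monomial of $Z_i$ that vanishes on the whole boundary gives that of a point. So the higher cohomology vanishes, and $H^0$ consists of the functions on $\coprod Z_i$ that agree along the branches.

The induced involution is monomial, free off the origin, and gives the required reflection. The last assertion is clear on each component.
\end{proof}

\begin{lem}\label{lem: H2}
$H^2(W,\Theta)=0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem: contraction} and the theorem on formal functions, it suffices to show that $H^2(W_k,\Theta|_{W_k})=0$ for the thickenings $W_k$ of $\pi^{-1}(0)$. The dualizing sheaf of $W_k$ is $\mathcal Hom(\OO_{W_k},\omega_W)\subset\omega_W$. So it is enough to show that a map $\alpha\colon\Theta\to\omega_W$ vanishing on the non-compact components is zero.

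Outside $\Sigma$ the sheaf $\Theta$ is locally free, and it restricts on a component $V$ to the trivial bundle $T_V(-\log\partial V)$. The bundle $\omega_W|_V$ is trivial too. Hence $\alpha$ is constant on each compact component. If $\alpha$ vanishes on a neighbouring component, it vanishes on the common curve, and so on $V$. As $W$ is connected, $\alpha=0$.
\end{proof}

\subsection{Smoothing and contracting}
\begin{proof}[Proof of Prop.~\ref{prop: suff}]
By Lemma \ref{lem: H2} and Proposition \ref{prop: glue}, $W$ has a formal deformation $\mathcal W$ with leading term $ts$ and the local models above. If $G\ne1$ we apply the proposition to $W/G$ and pull back. This is possible because the quotient map is \'etale away from the fixed points, near which it is given by the local models.

By Lemma \ref{lem: contraction}, $A:=H^0(\mathcal W,\OO)$ is a flat equivariant formal deformation of $\OO(Z)$, and $H^j(\mathcal W,\OO)=0$ for $j>0$.

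\smallskip
\noindent{\em Leading terms.} The fibres of $\pi$ over $Y_i\setminus0$ are points or chains of rational curves, and $\Theta$ is trivial near them. So $R^1\pi_*\Theta=0$ there, and locally over $Y_i\setminus0$ the deformation $\mathcal W$ is determined by its leading term. It is therefore the toric family of the subdivided $i$-th side. This family contracts to $xy=\pm t^{m_i}$, with $x,y$ as in Lemma \ref{lem: toric}. Thus $A$ has multiplicity $m_i$ and order $-\nu(D_i)$ along $Y_i$.

\smallskip
\noindent{\em The general fibre.} Pass to rigid generic fibres. The map $\pi_\eta$ from $\mathcal W_\eta$ to the affinoid of $A[1/t]$ is proper \cite{Lu}. Its source is smooth, and $R\pi_{\eta*}\OO=\OO$. Its target is Gorenstein of pure dimension two, since $Z$ is. Hence the target is normal, $\pi_\eta$ is a resolution, and the singularities are rational and Gorenstein, that is, RDP.

The group $G$ acts freely on $\mathcal W_\eta$. An automorphism of a tree of rational curves has a fixed point, so $G$ acts freely on the target too.

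\smallskip
\noindent{\em Convergence.} Define $A$ equivariantly by equations $F$ in $\C[x_1,\dots,x_N][[t]]$. Flatness means that finitely many relations lift. By equivariant Artin approximation \cite{BM}, for every $k$ there is a convergent equivariant deformation of $(Z,0)$ that agrees with $A$ modulo $t^k$. For large $k$ it has the same leading terms.

The other properties persist as well. Fix $\mu$, and consider the condition that some $N-2$ of the equations define, at a given point, a smooth surface or an RDP with Milnor number at most $\mu$. This is an open condition on a jet of $F$ of bounded order. So its validity on the whole general fibre means that some power $t^c$ lies in the ideal generated by $F$ and by finitely many fixed polynomials in the derivatives of $F$. This is unaffected by changing $F$ modulo $t^{c+1}$. The same applies to the ideal of the fixed locus of $G$.
\end{proof}

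\section{From a smoothing to a mirror}\label{sec: nec}

In this section we prove the converse of Proposition \ref{prop: suff}.

\begin{prop}\label{prop: nec}
If $Z/G$ has a smoothing with orders $\beta_i$, then it has a mirror with $\nu(D_i)=-\beta_i$.
\end{prop}

Let $\mathcal Z\to\Delta$ be the equivariant smoothing of $Z$. By Lemma \ref{lem: aut} we may assume that its leading terms are monomial. So along $Y_i\setminus0$ there are monomial coordinates $(x,z)$ on one sheet and $(y,z)$ on the other, in which the leading term is $c_it^{m_i}\,\partial_x\otimes\partial_y$ with $c_i\in\C^*$. Extend $\Omega_0$ to a generator $\Omega$ of $\omega_{\mathcal Z/\Delta}$, anti-invariant if $G\ne1$. Throughout, $t$ is real, positive and small, and $\ell:=-\log t$.

\subsection{The boundary of the Milnor fibre}
On $Z_i$ let $z',z''$ be the monomials that restrict to the coordinates of the two boundary curves. Fix small $0<\epsilon_1<\epsilon_2$. The sets
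\[\{\epsilon_1\le\max(|z'|,|z''|)\le\epsilon_2\}\subset Z_i\]
form a compact collar $K$ of the link of $Z$.

Fix a small $\delta>0$. Near each $Y_i$, replace the part $\{xy=0,\ |x|,|y|\le\delta\}$ of $K$ by the {\em neck} $\{xy=c_it^{m_i},\ |x|,|y|\le\delta\}$, attached through the coordinates $(x,z)$ and $(y,z)$. We obtain a manifold $R_t$ with monomial transition functions. It carries the form $\Omega_0=d\log x\wedge d\log z$ and an action of $G$.

The map $\Log=(-\log|x|,-\log|z|)$ makes $R_t$ a torus bundle over an integral affine annulus. The outer boundary of this annulus is a polygon with corners $\sigma_i$. Its sides have lengths $m_i\ell+O(1)$ and, by Lemma \ref{lem: toric}, self-intersections $-\beta_i$.

\begin{lem}\label{lem: collar}
There is an equivariant smooth embedding $\Phi_t$ of $R_t$ onto a collar of the boundary of the Milnor fibre $F_t\subset Z_t$, such that $\Phi_t^*\Omega-\Omega_0=O(t)$. The estimate is uniform in logarithmic coordinates, and holds for derivatives of any fixed order.
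\end{lem}
\begin{proof}
The annulus $K\cap Y_i$ has a Stein neighbourhood in $\mathcal Z$. So $x,y,z$ extend, and they embed a neighbourhood as a hypersurface $xy=tg$.

Move the critical point in the variables $x,y$ to the origin. The equation becomes
\[(1+tg_1)xy+tg_2x^2+tg_3y^2=h(z,t).\]
The left hand side factors as $x'y'$, with $x'\equiv x$ and $y'\equiv y$ modulo $t$. By the choice of coordinates, $h=c_it^{m_i}(1+O(t))$. Dividing $x'$ and $y'$ by the square root of the last factor, we get coordinates in which $\mathcal Z$ is exactly $xy=c_it^{m_i}$.

This defines $\Phi_t$ on the necks. There $\Omega=(1+tg_4)\Omega_0$, with $g_4$ holomorphic on a fixed neighbourhood of the annulus, which gives the estimate.

Near the rest of $K$ the map $\mathcal Z\to\Delta$ is a submersion. We define $\Phi_t$ there by a connection that agrees with the trivializations $(x,z)$ and $(y,z)$ at the ends of the necks. The estimate follows by compactness. All choices can be made equivariant by averaging.
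\end{proof}

\subsection{A symplectic Looijenga pair}
Write $\log x=-\xi+i\theta$ and $\log z=-\zeta+i\varphi$. Then
\[\omega_0:=\im\Omega_0=d\zeta\wedge d\theta-d\xi\wedge d\varphi,\qquad
\re\Omega_0=d\xi\wedge d\zeta-d\theta\wedge d\varphi .\]
So $\omega_0$ is a symplectic form on $R_t$ for which $\Log=(\xi,\zeta)$ is a moment map.

Truncate the corners of the outer polygon so that they become unimodular and there are at least three sides. We do this by small amounts independent of $t$, and symmetrically if $G\ne1$. Symplectic cutting along the new polygon gives a symplectic manifold $(M^+_t,\omega_0)$ with one boundary component. It contains a cycle $\wt D$ of symplectic spheres, whose self-intersections are those of the sides. They are therefore the self-intersections on a resolution of the mirror that we are looking for.

Attach $M^+_t$, by means of $\Phi_t$, to the minimal resolution of the inner part of $F_t$. Let $M$ be the connected component of the resulting closed $4$-manifold that contains $\wt D$.

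\begin{lem}\label{lem: symplectic}
For small $t$ there is a symplectic form $\omega$ on $M$ for which $\wt D$ is a cycle of symplectic spheres, meeting positively and transversally, and $[\wt D]$ is Poincar\'e dual to $c_1(M,\omega)$. If $G\ne1$, then $\iota$ acts freely on $M$ and $\iota^*\omega=-\omega$.
\end{lem}
\begin{proof}
Choose $\kappa=1+O(t)$ such that $\Phi_t^*\Omega/\kappa$ and $\Omega_0$ have the same integral over a torus fibre. On the inner part of $M$ we use $\im(\Omega/\kappa)$. It is symplectic, because $\Omega$ extends without zeros to the minimal resolution of an RDP.

On a collar $R'$ of the boundary of $M^+_t$, consider the closed form $\eta:=\im(\Phi_t^*\Omega/\kappa-\Omega_0)$. In the exact sequence of real cohomology
\[H^2(M^+_t)\to H^2(R')\to H^3(M^+_t,R')\cong H_1(\wt D)\cong\R,\]
the second map is integration over a torus fibre. Hence $\eta$ extends, after shrinking $R'$, to a closed form $\wt\eta$ on $M^+_t$.

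We can take $\wt\eta$ small. The pair $(M^+_t,R')$ is the union of pieces independent of $t$ and of $n$ products of a fixed manifold with an interval of length $O(\ell)$. Rescaling the intervals identifies it with a fixed pair, and changes $C^k$ norms by at most powers of $\ell$. On the fixed pair, write $\eta$ as a combination of finitely many fixed extendable closed forms plus an exact form, with linear bounds, and cut off the primitive. Lemma \ref{lem: collar} then gives $\wt\eta=O(t\ell^c)$ for some constant $c$. This tends to zero with $t$. So $\omega_0+\wt\eta$ is symplectic and keeps $\wt D$ symplectic. It glues with $\im(\Omega/\kappa)$ to give $\omega$.

Next we compute $c_1$. A $2$-form that spans with $\omega$ a positive plane for the wedge product determines a trivialization of the canonical bundle, up to homotopy. We use $\re(\Omega/\kappa)$ on the inner part and $\re\Omega_0$ on $M^+_t\setminus\wt D$; they are close on $R'$, so they can be interpolated.

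Take a toric almost complex structure on $M^+_t$, compatible with $\omega_0$ and exchanging base and fibre directions. Up to sign, its invariant $(2,0)$-form has real part $h\,d\xi\wedge d\zeta-d\theta\wedge d\varphi$ with $h>0$. So it defines the same homotopy class of trivializations as $\re\Omega_0$. This form has simple poles along $\wt D$, and therefore $c_1=[\wt D]$.

If $G\ne1$, then $\iota$ is monomial on $R_t$ and reverses $\omega_0$. So it descends to the cut, and we can average to make $\wt\eta$ anti-invariant. The fixed locus of an anti-symplectic involution is empty or a Lagrangian surface. As $\iota$ is free off the symplectic curve $\wt D$, it is free.
\end{proof}

We now use the following theorem of Li and Mak \cite[Thm.~1.3]{LM}: a closed symplectic $4$-manifold with a cycle of symplectic spheres representing $c_1$, as in Lemma \ref{lem: symplectic}, is symplectic deformation equivalent to a Looijenga pair with a K\"ahler form.

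Let $(\wt S,\wt D)$ be this pair. Contracting the chains that come from the truncated corners gives a pair $(S,D)$ satisfying (i) and (ii) of Definition \ref{def: mirror}, with $\nu(D_i)=-\beta_i$. This proves Proposition \ref{prop: nec} when $G=1$.

\subsection{The involution}
When $G\ne1$, the next lemma allows us to replace $\wt S$ by a pair with a symmetric toric model. This concludes the proof of Proposition \ref{prop: nec}.

\begin{lem}\label{lem: symmetric}
The cycle of self-intersections of $\wt D$, with the reflection induced by $\iota$, is that of a pair with a symmetric toric model.
\end{lem}
\begin{proof}
Let $\psi:=-\iota_*$, acting on $H_2(M,\Z)=H_2(\wt S,\Z)$. It is an isometry, it fixes $c_1$ and $[\omega]$, and it permutes the classes of the components of $\wt D$ by the reflection. Since $\iota$ is free, we have
\begin{equation}\label{eq: free}
\operatorname{tr}\psi=2,\qquad \gamma\cdot\psi\gamma\in2\Z\quad\text{for all }\gamma .
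\end{equation}
The first equality is the Lefschetz formula. The second holds because $\iota$ pairs off the intersection points of a general $2$-cycle with its image. By parity the reflection fixes no node, so it preserves two components $A$ and $A'$.

Deforming, we may assume that $\wt S$ has no $(-2)$-curves disjoint from $\wt D$ \cite[Prop.~4.1]{GHK2}. Then every negative curve is a component of $\wt D$ or a $(-1)$-curve. Let $\mathcal E$ be the set of classes of symplectic $(-1)$-spheres. It is invariant under symplectic deformation, and its elements are effective on $\wt S$ \cite{Mc}. So $\overline{NE}(\wt S)$ is the closed cone generated by the positive cone, the components of $\wt D$, and $\mathcal E$. Each of these three sets is preserved by $\psi$, hence so is $\overline{NE}(\wt S)$.

We can therefore run the $\psi$-equivariant minimal model program, which only uses the action on the cone (cf.~\cite[2.18]{KM}). By \eqref{eq: free} there is no invariant $(-1)$-curve. So each birational step contracts two disjoint $(-1)$-curves exchanged by $\psi$. It undoes a symmetric pair of corner or interior blow-ups, it does not contract $A$ or $A'$, and it preserves \eqref{eq: free}.

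On the final surface the invariant part of $H_2$ has rank at most $2$. As the trace is $2$, the whole of $H_2$ has rank $2$ and $\psi$ is the identity. Thus $K^2=8$, and $A^2$, $A'^2$ are even. There are two cases.

Suppose the cycle has a third component $C$, which we may take adjacent to $A$. Its reflection $C'$ is disjoint from $C$ and has the same class. So $C^2=0$, and every curve meeting $C$ meets $C'$. Hence the cycle is $A,C,A',C'$, with self-intersections $(2k,0,-2k,0)$. This is the cycle of the $\rho$-invariant fan with rays $\pm(1,0)$ and $(-k,\pm1)$.

Otherwise the cycle is $A+A'$, and $A^2+A'^2=4$. Since $\wt D$ has at least three components, both nodes are blown up in $\wt S$. This gives a cycle $(2k,-1,-2k,-1)$, which is obtained from the previous one by a symmetric pair of interior blow-ups.

In both cases, reversing the program and performing all the corner blow-ups first gives a symmetric toric model with the self-intersections of $\wt D$.
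\end{proof}

Theorem \ref{thm: local} is now proved. Corollary \ref{cor: list} follows from it, together with Proposition \ref{prop: exist}, Lemma \ref{lem: slt} and \S\ref{ssec: points}.

\begin{ex}
The poles of a leading term can be arbitrarily bad. For $k\ge2$, the smoothing $x^2=(yz+t)^2+ty^k$ of the degenerate cusp $x^2=y^2z^2$ has order $-k-2$ along the $z$-axis and $k-2$ along the $y$-axis. A corresponding mirror is a Hirzebruch surface with two sections of self-intersections $k+2$ and $2-k$.
\end{ex}

\section{Smoothability of projective slc surfaces}\label{sec: global}

In this section we combine the local results with Proposition \ref{prop: glue}.

\subsection{Proof of Theorem \ref{thm: main}}\label{ssec: main}

\begin{proof}[Proof of {\rm(i)}]
Condition (a) is clear. Let $t^ms$ be the leading term of a smoothing, and at each cuspidal point choose the mirror given by Proposition \ref{prop: nec}. By \eqref{eq: degree} and \eqref{eq: excess},
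\[e(B)=\sum_{b\text{ pinch}}(\ord_b(s)+2)+\sum_{b\text{ orbifold double crossing}}\ord_b(s),\]
where ordinary double crossings are included in the second sum. All terms are nonnegative by Lemma \ref{lem: slt}.
\end{proof}

\begin{proof}[Proof of {\rm(ii)} and {\rm(iii)}]
Choose a local smoothing at each normal singular point. At each cuspidal point choose one by Proposition \ref{prop: suff}. In case (ii) we use the mirrors of condition (b). In case (iii) we use a smoothing with equal multiplicities on all branches, fixed once for each germ, and we set $c_b:=\ord_b(s)+1$. For a triple point we can use $xyz=t$, which gives $c_b=0$.

Consider the rational sections of $\cT^1_X$ along $B$ whose order is at least that of the chosen smoothing at the cuspidal branches, at least $-2$ at the pinch points, and at least $0$ elsewhere. They form a line bundle $\mathcal L_B$ on the normalization $B'$. By \eqref{eq: degree}, its degree is $e(B)$.

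\smallskip
\noindent{\em Matching the leading terms.} We want an even integer $m_B$ and a section $s_B$ of $\mathcal L_B$ with the following properties. The zeros of $s_B$ are simple and lie at ordinary double crossings. At each cuspidal branch of $B$, the local smoothing has multiplicity $m_B$, and its leading term has the same value as $s_B$ in the fibre of $\mathcal L_B$. We are free to make a base change $t\mapsto ct^k$ in each local smoothing. This multiplies the multiplicity $m$ on a branch by $k$, and the section on that branch by $c^{m}$.

In case (ii) each $B$ is a smooth rational curve, and the incidence graph of components and cuspidal points is a forest. So we can choose the exponents $k$ to make the multiplicities even and constant along each $B$. Since $e(B)\ge0$, we can choose $s_B$ with the required zeros. Then we move outwards from a root of each tree, rescaling alternately a section $s_B$ and a local parameter, to make the values agree.

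In case (iii) we make all multiplicities equal to one even integer. Let $\mathfrak b$ be the sum of the cuspidal branches on $B'$. The hypothesis says that $\deg\mathcal L_B(-\mathfrak b)\ge2g(B)$, so this bundle is globally generated and has no $H^1$. We can therefore prescribe the values of $s_B$ along $\mathfrak b$. By Bertini's theorem, a general section with these values has the required zeros.

By Lemma \ref{lem: aut}(i), after an automorphism each cuspidal smoothing has leading term exactly $t^{m_B}s_B$. Lemma \ref{lem: slt} gives local smoothings with this leading term at pinch points and orbifold double crossings. At a zero of $s_B$ we take $xy=t^{m_B}s_B$, whose general fibre is smooth.

\smallskip
\noindent{\em Gluing.} Let $E\subset Y$ be the divisor of zeros of the sections $s_B$. We claim that $\cQ'$ contains $m\cdot\OO_Y(E)$. At orbifold double crossings and pinch points, the fields $x\partial_x$ and $u\partial_u+v\partial_v$ show that $\cQ\supset\OO_Y$. At a point of $E$, the function $\lambda(\partial_z)$ has a simple pole. At a cuspidal point, $\cQ$ contains the maximal ideal of each branch by Lemma \ref{lem: aut}(ii), so $\cQ+\C m\supset m\cdot\OO_Y$. This proves the claim.

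The inclusion has finite colength, and $m\cdot\OO_Y(E)\cong\OO_Y(E)$. Moreover $H^1(\OO_Y(E))=0$. In case (ii) this follows from $H^1(\OO_Y)=0$. In case (iii) it holds because $\OO_Y(E)$ contains $\bigoplus_B\OO_{B'}(E-\mathfrak b)$ with finite colength, and the summands have degree at least $2g(B)$. Hence $H^1(\cQ')=0$, and Proposition \ref{prop: glue} gives a formal deformation of $X$ with the chosen local models.

For $r$ sufficiently divisible, the sheaves $\omega^{[r]}$ of the local models glue to a line bundle, which is ample or anti-ample. By GAGA and Grothendieck's existence theorem we obtain a projective $\Q$-Gorenstein family over $\C[[t]]$. Its completed local rings at closed points are those of the local models, so its generic fibre has only RDP. The stack of polarized $\Q$-Gorenstein families is algebraic and locally of finite type \cite{AH}. So $X$ has a smoothing over a curve.
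\end{proof}

\subsection{Del Pezzo surfaces}\label{ssec: dP}

\begin{proof}[Proof of Cor.~\ref{cor: dP}]
We check the hypotheses of Theorem \ref{thm: main}(ii). The divisor $-(K_{\bar X}+\bar Y)$ is ample.

By Kodaira vanishing for slc varieties \cite{Fu}, $H^1(\OO_X)=0$. The ideal of $Y$ is the pushforward of $\OO_{\bar X}(-\bar Y)$, whose $H^2$ is dual to $H^0(K_{\bar X}+\bar Y)=0$. Hence $H^1(\OO_Y)=0$.

The space $H^2(T_X)$ is dual to $\Hom(T_X,\omega_X)$. Outside a finite set, the pullback of $T_X$ to $\bar X$ is $T_{\bar X}(-\log\bar Y)$ modulo torsion. So a nonzero map $T_X\to\omega_X$ gives, on some component of $\bar X$, a nonzero map
\[\OO_{\bar X}(-K_{\bar X}-\bar Y)\to\Omega^{[1]}_{\bar X}(\log\bar Y).\]
This contradicts the Bogomolov--Sommese vanishing theorem for log canonical pairs \cite[Thm.~7.2]{GKKP}.
\end{proof}

\begin{ex}
Let $X$ be a del Pezzo surface with a degenerate cusp. By \cite[\S5]{Ha} this is its only cuspidal point, and the branches correspond to the components $B_1,\dots,B_n$ of $Y$, which carry no pinch points. An interior blow-up lowers $\nu(D_i)$ by one, so condition (b) asks for a mirror with $\nu(D_i)=-\nu(\bar B_i)$. In other words, one explicit cycle of integers has to be the anticanonical cycle of a rational surface. For the cone over a cycle of $n$ lines in $\pp^{n-1}$ it is $(-2,\dots,-2)$, and we recover the known bound $n\le9$.
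\end{ex}

\begin{ex}\label{ex: scroll}
Let $X$ be obtained from $\F_k$, $k\ge1$, by gluing the negative section to itself through an involution. It is a semi-smooth del Pezzo surface of degree $k+4$ with two pinch points, and $e(Y)=4-k$. So $X$ is smoothable if and only if $k\le4$. By \cite{FFP}, $\cT^1_X|_Y$ has degree $2-k$. Thus for $k=3,4$ the surface is smoothable, although every first order deformation is locally trivial at the general point of $Y$.
\end{ex}

\appendix
\section{Proof of Proposition \ref{prop: exist}}\label{app: A}

The minimal resolutions of the germs $\Spec\C[\sigma_i\cap N_i]$ prescribe chains of curves of self-intersection at most $-2$. We need an anticanonical cycle made of these chains and of curves $D_1,\dots,D_n$, whose self-intersections are free. We keep one $D_i$ free, together with its reflection if $G\ne1$, and we prescribe $-2$ for the others. Interior blow-ups lower self-intersections. So it suffices to find a cycle of the right length in which all curves that are not free have self-intersection at least $-2$.

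\subsection{The case $G=1$}
Start from a nodal cubic in $\pp^2$ and blow up its node. Continue by blowing up the intersection of the last exceptional curve with a fixed branch of the cubic. This gives cycles of every length in which all curves other than the cubic have self-intersection $-1$ or $-2$.

\subsection{The case $G\ne1$}
If $\iota$ preserves $Z_i$, it acts on $N_i$ as $\rho$. No unimodular cone has its two rays exchanged by $\rho$. So the corresponding chain has a middle curve, and its self-intersection is even. The cycle therefore has the form
\[A,\ C_1,\dots,C_k,\ A',\ C_k,\dots,C_1,\]
where the prescribed values of $A^2$ and $A'^2$ are even. We give a $\rho$-invariant fan by listing its rays in the upper half plane; the curves $A$ and $A'$ correspond to $(1,0)$ and $(-1,0)$.

If $C_j$ is free, take
\[(1,1),\dots,(1,j-1),\ (0,1),\ (-1,k-j),\dots,(-1,1).\]
If $A$ is free and $k\ge1$, take $(k-1,1),\dots,(1,1),(0,1)$. In both cases the curves that are not free have self-intersection at least $-2$, and $A^2$, $A'^2$ are even. So symmetric interior blow-ups give the prescribed values.

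If $k=0$, we first blow up both nodes in the cycle to be realized. It becomes $A,C_1,A',C_1$, with $C_1^2=-1$ and with $A^2$, $A'^2$ even and nonpositive. This is obtained from the toric boundary of $\pp^1\times\pp^1$ by symmetric interior blow-ups. \qed

\end{document}
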